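\documentclass[11pt]{amsart}
\usepackage{amssymb,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\TT}{\mathcal T}
\newcommand{\CC}{\mathcal C}
\newcommand{\cA}{\mathcal A}
\newcommand{\YY}{\mathcal Y}
\newcommand{\ep}{\epsilon}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Hess}{\operatorname{Hess}}

\begin{document}
\title{Short curves along Weil--Petersson geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A path in the Teichm\"uller space $\TT(S)$ of a surface $S$ is a family of hyperbolic metrics, and one would like to know which closed curves become short in it. The answer records the thin regions of $\TT(S)$ that the path visits. These regions are organized by the complex of curves $\CC(S)$.

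Masur and Minsky \cite{MM1} proved that $\CC(S)$ is hyperbolic by following the short curves along Teichm\"uller geodesics. Their subsurface coefficients $d_Y$ \cite{MM2} were later used to find the short curves of a hyperbolic 3-manifold \cite{Min,BCM}, and by Rafi \cite{Raf1} to find those of a Teichm\"uller geodesic. Brock, Masur and Minsky \cite[Conjecture 1.8]{BMM1} conjectured that a \emph{Weil--Petersson} geodesic has the same short curves as the 3-manifold with the same ending laminations. In combinatorial form \cite[Conjecture 1.3]{Mod}, this says that a curve becomes short if and only if it is a boundary curve of a subsurface with large coefficient.

Minsky and Modami \cite{MiMo} disproved the ``only if'' half. A curve can be shortened indirectly, as the boundary of a subsurface which is filled by others with large coefficients, and they conjectured a characterization of short curves based on this phenomenon. Results toward the ``if'' half have required restrictions on the remaining coefficients, such as bounded combinatorics or narrowness \cite{BMM2,Mod,MiMo}.

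We determine here the short curves of an arbitrary Weil--Petersson geodesic. Let $\gamma$ be a geodesic segment in $\TT(S)$ from $x$ to $y$, and let $\alpha$ be a curve. Fix any $R\ge3$, and let $I_\alpha$ be the interval of times at which $\gamma$ is within distance $R$ of the stratum where $\alpha$ is pinched. Call a subinterval $J$ \emph{$N$-free} if some curve crossing $\alpha$ is disjoint from every non-annular subsurface $Y$ for which $\gamma(J)$ has diameter greater than $N$ in $\CC(Y)$. An \emph{$N$-cover} of an interval $I$ is a family of at most $N$ closed subintervals such that, for each $t\in I$, one of them contains all points within $\dist(t,\partial I)/N$ of $t$. Let $N_\alpha(\gamma)$ be the least integer $N\ge1$ for which $I_\alpha$ has an $N$-cover by $N$-free intervals, and set
$$
K_\alpha(\gamma)=\max\{N_\alpha(\gamma),\ d_\alpha(x,y),\ 1/\ell_\alpha(x),\ 1/\ell_\alpha(y)\}.
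$$
Here $\ell_\alpha$ is hyperbolic length and $d_\alpha$ is relative twisting about $\alpha$.

\begin{theorem}[Short Curves]\label{main}
Let $S$ be an oriented surface of finite type, and let $\gamma$ and $\alpha$ be as above.
\begin{enumerate}
\item For each $\ep>0$ there is $A$ such that $K_\alpha(\gamma)>A$ implies $\min_\gamma\ell_\alpha<\ep$.
\item For each $A$ there is $\ep>0$ such that $\min_\gamma\ell_\alpha<\ep$ implies $K_\alpha(\gamma)>A$.
\end{enumerate}
The constants depend on $S$ and $R$, but not on $\gamma$ or $\alpha$.
\end{theorem}

Informally, $N_\alpha$ is large in two situations. The subsurfaces in which $\gamma$ moves may block all the curves crossing $\alpha$ many times over. Or they may do so once, during a window that is brief compared with the time spent near the stratum before and after it.

As a first consequence we obtain the remaining half of the Brock--Masur--Minsky conjecture.

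\begin{theorem}[Large Coefficients]\label{large}
For each $\ep>0$ there is $A=A(S,\ep)$ with the following property. If $Y$ is a proper subsurface, possibly an annulus, and $d_Y(x,y)>A$, then at some point of the Weil--Petersson geodesic $[x,y]$ all curves of $\partial Y$ have length less than $\ep$.
\end{theorem}

\begin{corollary}\label{threeman}
For each $\ep>0$ there is $\delta=\delta(S,\ep)>0$ with the following property. Let $g$ be a bi-infinite Weil--Petersson geodesic with filling ending laminations, and let $Q\cong S\times\mathbb R$ be the hyperbolic 3-manifold with the same ending laminations. Every simple curve $\alpha$ of length less than $\delta$ in $Q$ satisfies $\inf_g\ell_\alpha<\ep$.
\end{corollary}

In the other direction, filling by large subsurfaces is the only further source of short curves.

\begin{theorem}[Filling]\label{filling}
For each $A\ge 1$ there is $\ep=\ep(S,A)>0$ with the following property. Suppose that $\ell_\alpha\ge1/A$ at $x$ and $y$, and $\ell_\alpha<\ep$ somewhere on $[x,y]$. Then either $d_\alpha(x,y)>A$, or $\alpha$ is a boundary curve of a subsurface filled by non-annular subsurfaces $Y$ with $d_Y(x,y)>A$.
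\end{theorem}

The number $N_\alpha$ refers to the coarse itinerary of $\gamma$, and one might hope to replace it by a condition on which coefficients of $(x,y)$ are large. This is impossible.

\begin{theorem}[Threshold]\label{threshold}
On the sphere with eleven punctures there are subsurfaces $D_1,\dots,D_4$ filling a punctured disk with boundary $\alpha$, mapping classes $f_i$ supported and pseudo-Anosov on $D_i$, and a point $o\in\TT(S)$, with the following property. For positive integers $p,q,r,s$ let
$$
x_n=f_2^{-pn}f_4^{-qn}o,\qquad y_n=f_1^{rn}f_3^{sn}o .
$$
The four coefficients $d_{D_i}(x_n,y_n)$ grow linearly in $n$, and all others are bounded. The minimum of $\ell_\alpha$ on $[x_n,y_n]$ tends to $0$ if $ps\ge qr$, and is bounded away from $0$ if $ps<qr$.
\end{theorem}

Thus the converse of Theorem \ref{filling} is false. Indeed, no criterion that is insensitive to bounded multiplicative errors in the coefficients of the endpoints can characterize the short curves.

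\medskip

Our method resembles that of \cite[\S5]{MM1}. There a long stretch of a Teichm\"uller geodesic is shown to be short, as seen from $\CC(S)$, by producing a nested sequence of subsurfaces that must terminate. Those subsurfaces are built from a flat metric, which a Weil--Petersson geodesic does not provide. We grow ours from convexity. By Wolpert's Hessian estimate \cite{Wol3}, each unit of motion next to a curve that is not short uses up a definite amount of the convexity of its length. One step of the argument uses an ultrafilter, so the constants we obtain are not effective.

\section{Outline of the Proof}\label{outline}

We first collect the results we shall quote, and then state the two propositions on which Theorem \ref{main} rests. These are proved in Sections \ref{nested} and \ref{medians}, and combined in Section \ref{proof}. The other theorems are deduced in Section \ref{ends}.

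Throughout, $S$ has genus $g$, $n$ punctures and complexity $\xi(S)=3g-3+n\ge1$. Curves are simple, essential and non-peripheral, and two curves \emph{cross} if their intersection number is positive. Unless we say otherwise, the word ``bounded'' and the letter $C$ refer to constants depending only on $S$ and on the parameters of the statement being proved. We write $a\lesssim b$ for $a\le Cb+C$, and $a\asymp b$ if also $b\lesssim a$.

\subsection{The Weil--Petersson metric}
Let $(X,d)$, or $X(S)$, be the Weil--Petersson completion of $\TT=\TT(S)$. For a multicurve $\sigma$ let $X_\sigma$ be the set where every curve of $\sigma$ has length $0$.

\begin{itemize}
\item[(W1)] $X$ is CAT(0). The set $X_\sigma$ is closed and convex, and is the metric product of the spaces $X(Y)$ for the components $Y$ of $S\setminus\sigma$. A geodesic with one endpoint in $\TT$ lies in $\TT$, except perhaps for its other endpoint \cite{Mas,DW,Wol2}.

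\item[(W2)] Length functions are convex along geodesics of $\TT$ \cite{Wol1}. We have $d(x,X_\sigma)^2\le2\pi\sum_{\alpha\in\sigma}\ell_\alpha(x)$. For each $L$ the functions $\min(\ell_\alpha,L)^{1/2}$ are uniformly Lipschitz on $X$ \cite{Wol3}.

\item[(W3)] For a harmonic Beltrami differential $\mu$,
$$3\pi\Hess\ell_\alpha(\mu,\mu)\ge\int|\mu|^2P_\alpha\,dA,$$
where $P_\alpha=\sum e^{-2\dist(\cdot,\tilde\alpha)}$, summed over the lifts of $\alpha$ \cite{Wol3}. By the first variation formula, $|d\ell_\beta(\mu)|\le C\int_\beta|\mu|\,ds$ (see \cite{Wolf}).
\end{itemize}

We also use the collar lemma and two standard consequences of Bers' theorem \cite{Bus}. A multicurve of bounded length extends to a pants decomposition of bounded length. If $\ell_\alpha(x)\ge\ep$, then some curve crossing $\alpha$ has length at most $L(\ep)$ at $x$.

\subsection{Subsurface projections}
Subsurfaces are connected and essential, and are not pairs of pants. A \emph{domain} is a non-annular subsurface, possibly $S$. We write $\partial Y$ for the multicurve of non-peripheral boundary curves of $Y$; for an annulus this is the core. A multicurve \emph{cuts} $Y$ if its projection to $\CC(Y)$ is nonempty.

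For $x\in\TT$ let $\pi_Y(x)$ be a vertex in the projection of a short marking of $x$. For domains $Y$ this extends to $x\in X$, using a bounded length pants decomposition. We write $d_Y$ and $\diam_Y$ for distances and diameters of projections, and
$$(x|y)^Y_z=\tfrac12\big(d_Y(x,z)+d_Y(y,z)-d_Y(x,y)\big).$$
There is $M=M(S)$ for which the following hold.

\begin{itemize}
\item[(C1)] Each $\CC(Y)$ is hyperbolic. Disjoint curves cutting $Y$ project within $M$ of each other. If $\beta$ cuts $Y$ and $\ell_\beta(x)\le L$, then $d_Y(x,\beta)\le C(L)$ \cite{MM1,MM2}.

\item[(C2)] If $\partial Y$ cuts $U$ and $\partial U$ cuts $Y$, then $\min\{d_Y(x,\partial U),d_U(x,\partial Y)\}\le M$ \cite{Beh}.

\item[(C3)] Let $Y$ be properly nested in $U$. If the curve $\pi_U(x)$ cuts $Y$, then $d_Y(x,\pi_U(x))\le M$. If $d_Y(x,y)>M$, every geodesic of $\CC(U)$ from $x$ to $y$ has a vertex that does not cut $Y$, and this vertex is within $M$ of $\partial Y$ \cite{MM2,BKMM}.

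\item[(C4)] Let $[a]_\theta$ be $a$ if $a\ge\theta$ and $0$ otherwise. For each $\theta\ge M$, with constants depending on $\theta$, we have $d(x,y)\asymp\sum_U[d_U(x,y)]_\theta$, summed over domains \cite{MM2,Bro}.

\item[(C5)] Any $x,y,z\in X$ have a \emph{median} $m\in X$, which in each domain projects within $M$ of a center of the triangle $xyz$ \cite{BM2}. Any $x$ has a \emph{gate} $x_\sigma\in X_\sigma$, with $d_U(x,x_\sigma)\le M$ for each domain $U$ not cut by $\sigma$ \cite{BM1,BKMM}. By (C4),
$$d(x,X_\sigma)\asymp d(x,x_\sigma)\asymp\sum_{U\text{ cut by }\sigma}[d_U(x,\sigma)]_\theta .$$
\end{itemize}

Since $\theta$ is arbitrary, inequalities among the $d_U$ that hold up to a bounded additive error can be summed over domains to give inequalities $\lesssim$ among distances. We call this \emph{summing}. It shows, for instance, that medians are coarsely Lipschitz.

Finally we need a case of the length estimate in \cite[\S7]{CRS}. Let $V$ be a domain of complexity one, and let $\alpha,\beta$ be curves in $V$ that cross minimally. If $\alpha$ and $\partial V$ have length at most $L$ at $x\in\TT$, then
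\begin{equation}\label{length}
\left|\frac{\ell_\beta(x)}{i(\alpha,\beta)}-2\log\frac1{\ell_\alpha(x)}-\ell_\alpha(x)\,d_\alpha(x,\beta)\right|\le C(L).
\end{equation}

Two simple consequences of these facts will be used repeatedly.

\begin{lemma}\label{passage}
Let $Y$ be a proper subsurface, and suppose that $d_Y(x,z)$ and $d_Y(y,z)$ are at least $3M$. Then $d_U(z,\partial Y)\le(x|y)^U_z+2M$ for every domain $U$ cut by $\partial Y$.
\end{lemma}

\begin{proof}
If $Y$ is nested in $U$, the geodesics of $\CC(U)$ from $z$ to $x$ and to $y$ both pass within $M$ of $\partial Y$, which gives the inequality. Otherwise $\partial U$ cuts $Y$. We may assume $d_U(z,\partial Y)>M$, so $d_Y(z,\partial U)\le M$ by (C2). Then $x$ and $y$ are more than $M$ from $\partial U$ in $\CC(Y)$. Hence they are within $M$ of $\partial Y$ in $\CC(U)$, and the inequality follows again.
\end{proof}

\begin{lemma}\label{fill}
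Let $\cA$ be a set of boundedly many curves with connected union, filling a subsurface $W$, and let $\sigma\in\partial W$. Then $d(x,X_\sigma)\lesssim\sum_{a\in\cA}d(x,X_a)$. Adding to $\cA$ a curve that crosses $\sigma$ keeps the union connected and increases $\xi(W)$.
\end{lemma}

\begin{proof}
A curve crossing $\sigma$ crosses some $a\in\cA$ and is not contained in $W$. This gives the second claim. It also shows that a domain $U$ cut by $\sigma$ is cut by some $a\in\cA$. Then $d_U(x,\sigma)\le d_U(x,a)+M$, and we sum.
\end{proof}

\subsection{Covers}
For $t\in I$ and $0<\theta\le1$, let $B_\theta(t)$ be the interval with center $t$ and radius $\theta\dist(t,\partial I)$. An $N$-cover has at most $N$ members, and each $B_{1/N}(t)$ lies in one of them. We speak of a \emph{bounded cover} when $N$ is bounded.

\begin{lemma}\label{covers}
\begin{enumerate}
\item An $N$-cover restricts to an $N$-cover of any closed subinterval. Replacing each member by an $N'$-cover of it gives an $NN'$-cover.
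\item Let $\theta\le1/2$ and subdivide $I$ at points $t_1,\dots,t_k$. The resulting pieces, together with the intervals $B_\theta(t_j)$, form an $N(k,\theta)$-cover.
\item If $f:I\to[0,D]$ is continuous and convex and $\eta>0$, then $I$ has an $N(D,\eta)$-cover by intervals on which $f$ varies by at most $\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from the definition. For (2), either $B_{\theta/4}(t)$ lies in a piece, or it contains some $t_j$ and then lies in $B_\theta(t_j)$. For (3), note that $f$ has total variation at most $2D$, and that $|f'(t)|\le D/\dist(t,\partial I)$. So $f$ varies by at most $4\theta D$ on any $B_\theta(t)$, and (2) applies.
\end{proof}

The overlaps in a cover are there to make the following true.

\begin{lemma}[Maximum Principle]\label{maximum}
Let $c>0$, and suppose that $\psi:[a,b]\to\mathbb R$ is within $c$ of a convex function on each member of an $N$-cover. Then $\psi\le\max\{\psi(a),\psi(b)\}+23N^2c$.
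\end{lemma}

\begin{proof}
Subdivide $[a,b]$ at the endpoints $t_1,\dots,t_k\in(a,b)$ of the members, where $k\le2N$. Each piece lies in a member. Let $G_j$ be the tent function that is $1$ at $t_j$ and $0$ at $a$ and $b$. The function $u=\psi-10Nc\sum G_j$ is still within $c$ of a convex function on each member. Hence some endpoint $t$ of a piece has $u(t)>\sup u-3c$.

At $t_j$, the function $G_j$ exceeds its average over the two ends of $B_{1/N}(t_j)$ by at least $1/(2N)$. That interval lies in a member, so $u(t_j)\le\sup u+2c-5c$. Therefore $t$ is $a$ or $b$. Since $\psi\le u+20N^2c$, the lemma follows.
\end{proof}

\subsection{The two propositions}
The first proposition says that curves whose strata stay near a geodesic can be enclosed, locally, in a subsurface that is nearly pinched off and nearly at rest.

\begin{proposition}[Isolation]\label{isolation}
Given $D,L,\ep'>0$ there is $N$ such that the following holds. Let $\cA$ consist of one curve or of two crossing curves. Let $\gamma:J\to\TT$ be a geodesic segment that stays within $D$ of $X_a$ for each $a\in\cA$. Then $J$ has an $N$-cover such that, for each member $J'$, there is a subsurface $W$ filled by a set of curves containing $\cA$, for which:
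\begin{enumerate}
\item every curve of $\partial W$ has length less than $\ep'$ throughout $J'$;
\item a curve in $W$ that has length at most $L$ at some time of $J'$ has length at most $L+1$ throughout $J'$.
\end{enumerate}
\end{proposition}

Both halves of Theorem \ref{main} come from this. If $\alpha$ is never short, it lies in the interior of $W$, so a curve crossing it stays bounded and $J'$ is free. Conversely, on a free interval we can enclose $\alpha$ together with a curve crossing it. Formula \eqref{length} then shows that $\log(1/\ell_\alpha)$, corrected for twisting, is locally close to a convex function, and the Maximum Principle bounds it.

To compare a geodesic with its endpoints we also need an auxiliary coarse estimate. Put $\rho(x,z,y)=d(z,m)$, where $m$ is the median of $x,y,z$. For each domain $U$, the distance $d_U(z,m)$ equals $(x|y)^U_z$ up to a bounded error.

\begin{proposition}\label{hull}
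The quantity $\rho(x,z,y)$ is bounded whenever $z$ lies on the geodesic $[x,y]$ of $X$. In particular, for all domains $U$, the product $(x|y)^U_z$ is bounded and $\diam_U[x,y]\le d_U(x,y)+C$.
\end{proposition}

For the Teichm\"uller metric the analogous statement is due to Rafi \cite{Raf2}. For the Weil--Petersson metric see \cite{BrM} in low complexity and \cite{Mod} in the narrow case. We include a proof in the generality that we need.

\section{The nested subsurface argument}\label{nested}

\subsection{Motion uses up convexity}

\begin{lemma}\label{hessian}
If $\sigma$ and $\beta$ cross and have length at most $L$ at $x\in\TT$, then $(d\ell_\beta)^2\le C(L)\Hess\ell_\sigma$ at $x$.
\end{lemma}

\begin{proof}
By the collar lemma $\beta$ is not very short and crosses no very short curve. So the injectivity radius is bounded below on the $1$-neighborhood $E$ of $\beta$. On $E$ we have $P_\sigma\ge e^{-2(L+1)}$. The mean value inequality for holomorphic quadratic differentials gives $\sup_\beta|\mu|^2\le C\int_E|\mu|^2dA$. Now apply both parts of (W3).
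\end{proof}

\begin{lemma}\label{steps}
Let $\gamma:J\to\TT$ be a geodesic segment along which $\ep\le\ell_\sigma\le1$. Then $J$ has an $N(\ep)$-cover such that, on each member, a fixed curve crossing $\sigma$ has length at most $L(\ep)+1$.
\end{lemma}

\begin{proof}
Write $f=\ell_\sigma\circ\gamma$ and $L=L(\ep)$, and let $C_0$ be the constant of Lemma \ref{hessian} for $L+1$. By Lemma \ref{covers}(2) it suffices to find such curves on the pieces of a bounded subdivision, and on each $B_\theta(t)$ for a definite $\theta$.

Cut $J$ at a minimum of $f$. By symmetry we need only treat the part on which $f$ is non-increasing. Let $t_0$ be its left end. Given $t_i$, choose $\beta$ crossing $\sigma$ with length at most $L$ at $t_i$, and let $t_{i+1}$ be the first later time at which its length is $L+1$. If there is no such time in this part, we stop.

The function $\phi(t)=\ell_\beta(\gamma(t))-\ell_\beta(\gamma(t_i))$ is convex and vanishes at $t_i$, so $(t-t_i)\phi'\ge\phi$. Also $\phi(t_{i+1})\ge1$ and $f'(t_{i+1})\le0$. Integrating over $[t_i,t_{i+1}]$, first by parts, we obtain
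$$
f(t_i)-f(t_{i+1})\ \ge\ \int(t-t_i)f''\ \ge\ \frac1{C_0}\int(t-t_i)(\phi')^2\ \ge\ \frac1{C_0}\int_{\{\phi>0\}}\phi\phi'\ \ge\ \frac1{2C_0}.
$$
Hence the process stops after at most $2C_0$ steps.

Now let $t\in J$, let $\theta\le1/2$, and choose $\beta$ crossing $\sigma$ with length at most $L$ at $t$. On $B_\theta(t)$ we have $|f'|\le2/\dist(t,\partial J)$. Suppose $t'\in B_\theta(t)$ and $\ell_\beta\le L+1$ between $t$ and $t'$. By Lemma \ref{hessian} and the Cauchy--Schwarz inequality,
$$
|\ell_\beta(\gamma(t'))-\ell_\beta(\gamma(t))|^2\le C_0\,|t'-t|\,|f'(t')-f'(t)|\le4C_0\theta .
$$
If $4C_0\theta<1$, it follows that $\ell_\beta$ never reaches $L+1$ on $B_\theta(t)$.
\end{proof}

\subsection{Proof of Proposition \ref{isolation}}
Fix $\eta>0$, small in terms of $S$, $L$ and $\ep'$. We shall repeatedly pass to a bounded cover and treat its members separately, as Lemma \ref{covers}(1) allows. At each stage we have a set $\cA$ with connected union, filling a subsurface $W$, and $\gamma$ stays a bounded distance from $X_a$ for all $a\in\cA$.

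For $\sigma\in\partial W$ the function $f_\sigma(t)=d(\gamma(t),X_\sigma)$ is convex, and it is bounded by Lemma \ref{fill}. Pass to a bounded cover on whose members each $f_\sigma$ varies by at most $\eta$.

Suppose that on some member we have $F=\max f_\sigma>3\eta$. Slide the two endpoints along their shortest segments to $X_\sigma$, until they are at distance $2\eta$ from it. Let $\gamma'$ be the geodesic joining the new points, parametrized affinely by the same interval. It lies in $\TT$ by (W1). Convexity gives $d(\gamma(t),\gamma'(t))\le F-2\eta$ and $d(\gamma'(t),X_\sigma)\le2\eta$. Since $f_\sigma\ge F-\eta$, we have
$$\eta\le d(\gamma'(t),X_\sigma)\le2\eta .$$
By (W2), $\eta^2/(2\pi)\le\ell_\sigma\le1$ along $\gamma'$. Lemma \ref{steps} now gives a bounded cover, on each member of which some $\beta$ crossing $\sigma$ has bounded length along $\gamma'$. There $\gamma'$, and therefore $\gamma$, stays a bounded distance from $X_\beta$. Add $\beta$ to $\cA$ and repeat.

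Each repetition increases $\xi(W)$. After boundedly many rounds, then, every member satisfies $f_\sigma\le3\eta$ for all $\sigma\in\partial W$. By (W2) these curves have length at most $C\eta^2$, which proves (1). It also follows that $\gamma$ stays within $C\eta$ of $X_{\partial W}$, and so within $C\eta$ of a geodesic $\gamma_0$ in $X_{\partial W}$. Here $C$ depends only on $S$, and $\gamma_0=\gamma$ if $W=S$.

If $W$ is an annulus we are done. Otherwise each domain in $W$ is cut by a curve of $\cA$, so $\gamma_0$ has bounded projection to it. By (C4) for $W$, the $X(W)$-component of $\gamma_0$ is a geodesic of bounded length. It has constant speed, so we may pass to a bounded cover on whose members it moves by at most $\eta$. On $X_{\partial W}$ the length of a curve $\beta$ in $W$ depends only on this component. Hence $\min(\ell_\beta,L+2)^{1/2}$ varies along $\gamma$ by at most $C(S,L)\eta$ on each member. For small $\eta$ this proves (2). \qed

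\section{Geodesics and medians}\label{medians}

In this section we prove Proposition \ref{hull}, by induction on $\xi(S)$. The proof is a second nested subsurface argument, carried out at a large scale.

For a geodesic segment $J$, let $\rho(J)$ be the supremum of $\rho(x,z,y)$ over points $x,z,y$ lying in this order on $J$. A geodesic of $X_\alpha$ projects to geodesics in the factors, and has bounded projection to each domain cut by $\alpha$. By induction, $\rho$ is bounded on it. (When $\xi(S)=1$, the set $X_\alpha$ is a point.) Convexity of the metric therefore gives
\begin{equation}\label{nearstratum}
\rho(J)\lesssim r\qquad\text{if both ends of $J$ are within $r$ of $X_\alpha$.}
\end{equation}

Suppose there are segments $\gamma_n$ with $\rho_n=\rho(\gamma_n)\to\infty$, and fix a non-principal ultrafilter on the indices. In this section all points, curves, domains and intervals are sequences indexed by $n$. We suppress the index and write $\rho_*$ for $\rho_n$. The terms $O(\rho_*)$, $o(\rho_*)$ and ``bounded'' refer to limits along the ultrafilter, while $C$ depends only on $S$.

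Call a subsegment $J$ of $\gamma$ \emph{bad} if $\rho(J)$ is not $o(\rho_*)$. Call a curve $\alpha$ \emph{slow} on $J$ if $J$ stays within $O(\rho_*)$ of $X_\alpha$. We show that bad segments are much longer than $\rho_*$, and then find one whose slow curves fill $S$.

\subsection{Spreading a distance along a curve complex}\label{spread}
The following device is modelled on the treatment of asymptotic cones by Behrstock and Minsky \cite{BM1}.

Let $z,m\in X$ be such that $d(z,m)$ is $O(\rho_*)$ but not $o(\rho_*)$. Put $w(U)=[d_U(z,m)]_\theta$, for a large $\theta=\theta(S)$. Choose a domain $Y$ of least complexity for which $\sum_{U\subseteq Y}w(U)$ is not $o(\rho_*)$. Let $g:[0,l]\to\CC(Y)$ be a geodesic from $z$ to $m$.

Define a measure $\nu$ on $[0,l]$ as follows. Start with Lebesgue measure. For each domain $U\subsetneq Y$ with $w(U)>0$, add an atom of mass $w(U)$ at one vertex of $g$ that does not cut $U$. The total mass is not $o(\rho_*)$. The domains placed at a vertex $v$ lie in the components of $Y\setminus v$, which have lower complexity. So \emph{intervals of bounded length have mass $o(\rho_*)$}. In particular $l$ is unbounded.

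For $q\in X$ put $h(q)=(q|m)^Y_z\in[0,l]$. Thus $g(h(q))$ is, up to an error $C$, a point of $g$ nearest to $q$. Along a geodesic of $X$, $h$ changes by at most $C$ in unit time. In $\CC(Y)$, a geodesic from $q$ to $m$ stays at least $h(q)$ from $z$, and one from $q$ to $z$ stays at least $l-h(q)$ from $m$. By (C3), for $U\subsetneq Y$,
\begin{equation}\label{sides}
\begin{aligned}
d_Y(z,\partial U)<h(q)-M\ &\Longrightarrow\ d_U(q,m)\le M,\\
d_Y(m,\partial U)<l-h(q)-M\ &\Longrightarrow\ d_U(q,z)\le M.
\end{aligned}
\end{equation}
Suppose $h(q),h(q')\ge a$. Then $(q|q')^Y_z\ge a-C$. By \eqref{sides}, also $(q|q')^U_z\ge w(U)-2M$ for every $U$ placed in $[0,a-C]$. Summing,
\begin{equation}\label{retain}
\nu[0,a]\le C\rho(q,z,q')+o(\rho_*).
\end{equation}

Fix $c=c(S)$, large compared with $M$ and the hyperbolicity and Lipschitz constants above. If $z$ lies on a subsegment $J$ of $\gamma$, walk from $z$ in both directions, in unit steps, until $h\ge l-2c$ or an end of $J$ is reached. Call the resulting segment $J^*$. Then $h\le l-c$ on $J^*$. If $h\ge l-2c$ at both of its ends, then $J^*$ is bad by \eqref{retain}.

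\subsection{Bad segments}

\begin{lemma}\label{many}
A bad segment $J$ contains three bad subsegments with disjoint interiors, and its length is not $O(\rho_*)$.
\end{lemma}

\begin{proof}
Choose $x,z,y$ in order on $J$, with median $m$, such that $d(z,m)$ is not $o(\rho_*)$. Apply \S\ref{spread}. Note that $h(x),h(y)\ge l-C$. Choose $a$ so that $[0,a]$ and $[a,l]$ each carry at least half the mass of $\nu$. Both $a$ and $l-a$ are unbounded.

Suppose that $J$ is the union of a bounded number $N$ of subsegments with $\rho\le\ep\rho_*$. We claim that
\begin{equation}\label{claim}
\nu[0,a]\le C\ep\rho_*+o(\rho_*),
\end{equation}
where $C$ does not depend on $N$ or $\ep$.

Walk from $x$ to $z$ in unit steps, and mark the first points at which $h\le a-2cj$, for $j=0,\dots,2N$. Three of them, $x_1,z_1,y_1$ in order, lie in one subsegment. Their $h$-values decrease by at least $c$ each time and are a bounded distance from $a$, and $\rho(x_1,z_1,y_1)\le\ep\rho_*$. Walking from $y$ to $z$ gives $x_2,z_2,y_2$ in the same way. By \eqref{retain}, it suffices to show that $\rho(z_1,z,z_2)\le C\ep\rho_*+o(\rho_*)$.

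If $Y\ne S$, summing Lemma \ref{passage} gives $d(z_i,X_{\partial Y})\lesssim\ep\rho_*$, and we apply \eqref{nearstratum}.

If $Y=S$, let $m_i$ be the median of $x_i,z_i,y_i$. By hyperbolicity it projects within $C$ of $g(h(z_i))$, so $d_S(m_1,m_2)$ is bounded. Let $U$ be a proper domain with $d_U(m_1,m_2)>M$. By (C3), $\partial U$ is within $C$ of a point $g(b)$ with $|b-a|$ bounded. At least two of $x_i,z_i,y_i$ have $|h-b|\ge c/2$. By \eqref{sides}, each of these projects within $M$ of $z$ or of $m$ in $\CC(U)$. Hence $d_U(m_i,z)\le d_U(z,m)+C$, and so
$$d_U(m_1,m_2)\le2d_U(z,m)+C.$$
Those $U$ that have $w(U)>0$ are placed in an interval of bounded length, so summing gives $d(m_1,m_2)=o(\rho_*)$. Therefore $d(z_1,z_2)\le2\ep\rho_*+o(\rho_*)$. Since $z\in[z_1,z_2]$, we have $\rho(z_1,z,z_2)\lesssim d(z_1,z_2)$. This proves the claim.

Now fix $\ep>0$ so small that \eqref{claim} is false. Extending a segment by unit length increases $\rho$ by at most $C$. So we can cut $J$ into consecutive pieces with $\rho\le\ep\rho_*$, all but the last having $\rho\ge\ep\rho_*/2$. By the claim their number is unbounded. Each piece but the last is bad and has length $\gtrsim\ep\rho_*$.
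\end{proof}

\begin{lemma}\label{start}
Some bad segment has a slow curve.
\end{lemma}

\begin{proof}
Take $x,z,y,m$ as in the last proof, and let $J=[x,y]$. Then $J^*$ is bad. Let $q\in J^*$. If $Y\ne S$, then $d_Y(q,x)$ and $d_Y(q,y)$ are at least $c-C\ge3M$. Lemma \ref{passage} gives $d(q,X_{\partial Y})\lesssim\rho(x,q,y)\le\rho_*$, so the curves of $\partial Y$ are slow on $J^*$.

Suppose $Y=S$, and let $m'$ be the median of $x,q,y$. In $\CC(S)$, the projection of $m$ is coarsely the point nearest to $z$ on a geodesic from $x$ to $y$, and a geodesic from $q$ to $z$ stays at least $c$ from it. By hyperbolicity $d_S(m,m')\le C$, and the two geodesics are at least $c-C$ apart. So by (C3), a proper domain $U$ with $d_U(q,z)>M$ has $d_U(x,y)\le M$, and hence $d_U(m,m')\le C$. For every domain $U$, then,
$$d_U(q,z)\le d_U(q,m')+d_U(z,m)+C .$$
Summing shows that $J^*$ has length $O(\rho_*)$, contrary to Lemma \ref{many}.
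\end{proof}

\begin{lemma}\label{grow}
If $\alpha$ is slow on a bad segment $J$, then some curve crossing $\alpha$ is slow on a bad subsegment of $J$.
\end{lemma}

\begin{proof}
Let $J_1,J_2,J_3$ be bad subsegments, in this order. By \eqref{nearstratum}, $J_2$ has an endpoint $z$ whose distance to $X_\alpha$ is not $o(\rho_*)$. Apply \S\ref{spread} to $z$ and its gate $m=z_\alpha$. If $J^*$ reaches an end of $J$, it contains $J_1$ or $J_3$. So in every case $J^*$ is bad.

Since $l$ is unbounded, $\alpha$ cuts $Y$, and $d_Y(m,\alpha)\le C$. Thus the curve $\beta=\pi_Y(z)$ crosses $\alpha$. We show that it is slow on $J^*$. Let $U$ be a domain cut by $\beta$.

If $U\subseteq Y$, then $d_U(z,\beta)\le M$. Otherwise $\partial Y$ cuts $U$, and Lemma \ref{passage} with $x=y=m$ gives $d_U(z,\beta)\le d_U(z,m)+3M$. Summing, $d(z,X_\beta)=O(\rho_*)$.

Next let $q\in J^*$. If $\alpha$ cuts $U$, then $d_U(q,z)\le d_U(q,\alpha)+d_U(z,\alpha)$. If not, then $U$ neither contains $Y$ nor is disjoint from it. So $\partial U$ cuts $Y$, and $d_Y(m,\partial U)\le C$ because $\partial U$ is disjoint from $\alpha$. Since $l-h(q)\ge c$, we get $d_U(q,z)\le2M$, from \eqref{sides} if $U\subsetneq Y$ and from (C2) otherwise. Summing,
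$$d(q,X_\beta)\lesssim d(z,X_\beta)+d(q,X_\alpha)+d(z,X_\alpha)=O(\rho_*).\qedhere$$
\end{proof}

\subsection{Completion of proof}
Begin with the bad segment and the slow curve of Lemma \ref{start}. Suppose that the slow curves found so far fill $W\ne S$. Any $\sigma\in\partial W$ is slow, by Lemma \ref{fill}. Lemma \ref{grow} gives a slow curve crossing $\sigma$ on a smaller bad segment, and this increases $\xi(W)$. So we reach a bad segment $J$ with boundedly many slow curves filling $S$. Every domain $U$ is cut by one of them, say $a$, and $d_U(q,q')\le d_U(q,a)+d_U(q',a)$ for $q,q'\in J$. Summing shows that $J$ has length $O(\rho_*)$. This contradicts Lemma \ref{many} and proves Proposition \ref{hull}. \qed

\section{Proof of the short curve theorem}\label{proof}

\subsection{Curves that are never short}
Part (1) of Theorem \ref{main} is contained in the next lemma.

\begin{lemma}\label{notshort}
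Given $\ep>0$ there is $A$ with the following property. If $\ell_\alpha\ge\ep$ along a geodesic $\gamma=[x,y]$ in $\TT$, then $N_\alpha(\gamma)\le A$, and $\diam_Y\gamma\le A$ for every subsurface $Y$ with $\alpha\in\partial Y$, including the annulus about $\alpha$.
\end{lemma}

\begin{proof}
By Lemma \ref{passage} and Proposition \ref{hull} there is a bounded $D\ge R$ such that any $z\in\gamma$ with $d(z,X_\alpha)>D$ projects within $3M$ of $x$ or of $y$ in $\CC(Y)$. Let $J$ be the interval on which $\gamma$ is within $D$ of $X_\alpha$.

Let $L=L(\ep)$, and choose $\ep'<\ep$ so that no curve of length at most $L$ crosses one of length less than $\ep'$. Apply Proposition \ref{isolation} to $\cA=\{\alpha\}$ on $J$, and consider a member $J'$ with its subsurface $W$. Since $\ell_\alpha>\ep'$, the curve $\alpha$ is not in $\partial W$. Choose $\beta$ crossing $\alpha$ with length at most $L$ at one time of $J'$. It does not cross $\partial W$, so it lies in $W$, and it has length at most $L+1$ throughout $J'$. By (C1), $\gamma(J')$ has bounded projection to every subsurface cut by $\beta$.

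Restricting the cover to $I_\alpha\subseteq J$, we obtain a bound on $N_\alpha(\gamma)$. Each of the curves $\beta$ cuts $Y$, so $\diam_Y\gamma(J)$ is bounded too. Thus $\pi_Y(\gamma)$ lies in the union of three sets of bounded diameter. It is also coarsely connected, since every time has a neighborhood on which some curve crossing $\alpha$ has length at most $L+1$. Hence it has bounded diameter.
\end{proof}

\subsection{Free intervals}
The curve in the definition of a free interval need not be near the geodesic. We first replace it by one that is.

\begin{lemma}\label{free}
Given $A$ there is $D$ such that, if $J\subseteq I_\alpha$ is $A$-free, then $\gamma(J)$ stays within $D$ of $X_\beta$ for some $\beta$ crossing $\alpha$.
\end{lemma}

\begin{proof}
Increase $A$ so that $A\ge3M$, and so that $\diam_U\gamma(I_\alpha)\le A$ for all domains $U$ cut by $\alpha$. Let $\YY$ be the set of domains $Y$ with $\diam_Y\gamma(J)>A$. They are all disjoint from $\alpha$ and from a fixed curve crossing $\alpha$. Let $W$ be a maximal domain that contains these two curves and is disjoint from every member of $\YY$. By maximality, any curve crossing $\partial W$ cuts a member of $\YY$.

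Let $U$ be a domain cut by $\partial W$. Then $U\notin\YY$. Some curve in $U$ crosses $\partial W$, and hence cuts some $Y\in\YY$. As $\partial W$ does not cut $Y$, the domain $U$ is not contained in $Y$. So $\partial Y$ cuts $U$. Choose $q,q'\in\gamma(J)$ with $d_Y(q,q')>A$. Lemma \ref{passage}, with $z=q$ and $x=y=q'$, gives $d_U(q,\partial Y)\le A+2M$. Since $\partial Y$ is disjoint from $\partial W$, all of $\gamma(J)$ projects a bounded distance from $\partial W$ in $\CC(U)$.

By (C5), a point $z\in\gamma(J)$ is therefore a bounded distance from its gate in $X_{\partial W\cup\alpha}$. Take a bounded length pants decomposition of the gate, and let $\beta$ replace $\alpha$ in an elementary move. Then $d(z,X_\beta)$ is bounded. Since $\beta$ lies in $W$, it cuts no member of $\YY$. So (C5) bounds the distance to $X_\beta$ on all of $\gamma(J)$.
\end{proof}

\subsection{Completion of proof}
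It remains to prove part (2). Suppose $K_\alpha(\gamma)\le A$. We must bound $\ell_\alpha$ from below. Let $[a,b]$ be the interval on which $\ell_\alpha\le1$, which we may assume is nonempty. It lies in $I_\alpha$, because $R\ge3>\sqrt{2\pi}$. On it define
$$
\psi(t)=2\log\frac1{\ell_\alpha(\gamma(t))}+\ell_\alpha(\gamma(t))\,d_\alpha(\gamma(t),x).
$$
At times $a$ and $b$ we have $\ell_\alpha\ge1/A$. Either $\gamma(a)=x$, or $\ell_\alpha\ge1$ between $x$ and $\gamma(a)$. So $d_\alpha(\gamma(a),x)$ is bounded, by Lemma \ref{notshort}. Likewise $d_\alpha(\gamma(b),y)$ is bounded, and $d_\alpha(x,y)\le A$. Hence $\psi(a)$ and $\psi(b)$ are bounded.

By restriction, $[a,b]$ has an $A$-cover by $A$-free intervals. On each member let $\beta$ be given by Lemma \ref{free}, and apply Proposition \ref{isolation} to $\cA=\{\alpha,\beta\}$. Here we take $\ep'=1$, and $L\ge1$ such that any multicurve with lengths at most $1$ extends to a pants decomposition with lengths at most $L$. We obtain a bounded cover of $[a,b]$.

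Consider a member $J'$ with its subsurface $W$. The curve $\alpha$ is non-peripheral in $W$, since it crosses $\beta$. At one time of $J'$, extend $\partial W\cup\alpha$ to a pants decomposition $P$ with lengths at most $L$. Let $V\subseteq W$ be the component of the complement of $P\setminus\{\alpha\}$ that contains $\alpha$. Each curve of $\partial V$ lies in $W$ or in $\partial W$, so it has length at most $L+1$ throughout $J'$.

Choose a curve $\beta'$ in $V$ crossing $\alpha$ minimally. After Dehn twisting it about $\alpha$, we may assume that $d_\alpha(\beta',x)$ is bounded. By \eqref{length}, $\psi$ differs on $J'$ by a bounded amount from the convex function $\ell_{\beta'}(\gamma(t))/i(\alpha,\beta')$. The Maximum Principle now bounds $\psi$ on $[a,b]$. Since $\psi\ge2\log(1/\ell_\alpha)$, Theorem \ref{main} is proved. \qed

\section{End invariants}\label{ends}

We now take $R=3$ and express our results in terms of the ends of the geodesic.

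\subsection{Large coefficients and filling}

\begin{proof}[Proof of Theorem \ref{large}]
Suppose that at each point of $[x,y]$ some curve of $\partial Y$ has length at least $\ep$. By convexity, $[x,y]$ is then the union of at most $2\xi(S)$ segments, on each of which one fixed curve of $\partial Y$ has length at least $\ep$. Lemma \ref{notshort} bounds the projection of each segment to $\CC(Y)$, and hence bounds $d_Y(x,y)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{threeman}]
Let $\lambda^\pm$ be the ending laminations. Given $A$, there is $\delta=\delta(S,A)$ such that a simple curve of length less than $\delta$ in $Q$ is a boundary curve of a subsurface $Y$, possibly an annulus, with $d_Y(\lambda^-,\lambda^+)>A$ (\cite{Min,BCM}; see \cite[\S2]{BBCM}).

By the definition of ending laminations in \cite{BMM1}, there are points $x_n^\pm$ on $g$, and curves $\beta_n^\pm$ of uniformly bounded length at $x_n^\pm$, which converge projectively to measures supported on $\lambda^\pm$. Any Hausdorff limit of the $\beta_n^\pm$ contains $\lambda^\pm$. So for large $n$ we have $d_Y(x_n^-,x_n^+)>A-C$, where $C$ depends only on $S$. Now apply Theorem \ref{large}.
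\end{proof}

\begin{proof}[Proof of Theorem \ref{filling}]
Suppose that both alternatives fail. Consider the domains $Y$ not cut by $\alpha$ that have $d_Y(x,y)>A$. Since $\alpha$ is not a boundary curve of any component of the surface they fill, some $\beta$ crossing $\alpha$ is disjoint from all of them. A domain $U$ cut by $\beta$ is therefore cut by $\alpha$, or has $d_U(x,y)\le A$. In both cases $\diam_U\gamma(I_\alpha)$ is bounded, in the second by Proposition \ref{hull}. So $I_\alpha$ is itself $N$-free for a bounded $N$. Thus $K_\alpha(\gamma)$ is bounded, and Theorem \ref{main}(2) bounds $\ell_\alpha$ from below.
\end{proof}

\subsection{The threshold example}
We finish by proving Theorem \ref{threshold}. The coarse geometry of products of partial pseudo-Anosov maps, as used here, was studied by Clay, Leininger and Mangahas \cite{CLM}.

Arrange the punctures $1,\dots,11$ in a row. Let $D_i$ be the round disk about the punctures $2i-1,2i,2i+1$, and let $\alpha$ be the round curve about $1,\dots,9$. Consecutive disks overlap, and the other pairs are disjoint. Every curve crossing $\alpha$ cuts some $D_i$. However, there is such a curve that cuts only $D_2$, namely one surrounding the punctures $4$ and $10$. Similarly one surrounding $6$ and $10$ cuts only $D_3$.

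Let the $f_i$ be conjugates of one mapping class, with $f_i$ supported and pseudo-Anosov on $D_i$. After taking a power and composing with a boundary twist, we may assume that $f_i$ has bounded orbits in the annular complex of $\partial D_i$. The $f_i$ have a common translation length $\tau>0$ on the spaces $X(D_i)$. Choose $o$ with $\ell_\alpha(o)=1$.

The orbit $f_i^ko$ projects to a quasi-geodesic in $\CC(D_i)$, and has uniformly bounded projection to every other subsurface $U$. Indeed, unless $U$ is an annulus in $D_i$, it is cut by one of a fixed finite set of $f_i$-invariant curves. For annuli in $D_i$, which play no further role, this is the standard bounded combinatorics of a pseudo-Anosov orbit. The claims about the coefficients of $(x_n,y_n)$ now follow from the triangle inequality.

Let $\gamma:[0,T]\to\TT$ be the geodesic from $x_n$ to $y_n$. Then $\ell_\alpha=1$ at both ends, $I_\alpha=[0,T]$, and $d_\alpha(x_n,y_n)$ is bounded. By Theorem \ref{main}, we must show that $N_\alpha(\gamma)$ is bounded if $ps<qr$ and tends to infinity otherwise. Assume that $n$ is large.

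\smallskip\noindent{\bf The itinerary.}
By Proposition \ref{hull}, $\gamma(t)$ projects near $o$ in every domain other than the $D_i$. In $\CC(D_i)$ it projects near $f_i^{e_i(t)}o$, where
$$e_1\in[0,rn],\qquad e_2\in[-pn,0],\qquad e_3\in[0,sn],\qquad e_4\in[-qn,0].$$
There is a constant $c$ such that each $e_i$ changes by at most $c$ in unit time and, by (C2), $\min\{|e_i|,|e_{i+1}|\}\le c$. Let $t_1$ be the first integer time at which $|e_2|\le c$, and $t_2$ the last at which $|e_3|\le c$. At time $t_1-1$ we have $|e_1|,|e_3|\le c$, so $t_2\ge t_1-1$. At time $t_2+1$ we have $|e_2|,|e_4|\le c$. By (C4), the points $\gamma(t_1)$ and $\gamma(t_2)$ are a bounded distance from $f_4^{-j}o$ and $f_1^ko$ respectively, for some $j\in[0,qn]$ and $k\in[0,rn]$.

If $D_i$ and $D_{i'}$ are disjoint, the product structure (W1) gives $d(o,f_i^af_{i'}^bo)=\tau\sqrt{a^2+b^2}+o(n)$ for $a,b=O(n)$. So $T/\tau$ is, up to $o(n)$, the length of the plane polygonal path with vertices
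$$(-pn,-qn),\qquad(0,-j),\qquad(k,0),\qquad(rn,sn).$$
By the triangle inequality in $X$, no other choice of $j,k$ shortens this path by more than $o(n)$. After scaling by $1/n$, the path therefore converges to the unique shortest path from $(-p,-q)$ to $(r,s)$ that avoids the open second quadrant.

\smallskip\noindent{\bf The case $ps<qr$.}
The shortest path is a straight segment that misses the origin, so $(t_2-t_1)/T$ has a positive limit. Hence $[0,t_2]$ and $[t_1,T]$ form an $N$-cover, with $N$ independent of $n$. By Proposition \ref{hull}, the first interval has bounded projection to $D_3$ and the second has bounded projection to $D_2$. The two curves described above show that both are $N'$-free for a fixed $N'$. So $N_\alpha(\gamma)$ is bounded.

\smallskip\noindent{\bf The case $ps\ge qr$.}
The shortest path passes through the origin, so $j$, $k$ and $t_2-t_1$ are $o(n)$, while $t_1$ and $T-t_2$ are comparable to $n$. Fix $N$. For some $\kappa>0$ and all large $n$, the interval $B_{1/N}(t_1)$ contains $[t_1-\kappa n,\,t_2+\kappa n]$.

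On $[0,t_1]$, the geodesic $\gamma$ stays a bounded distance from a geodesic in the stratum of $\partial D_2\cup\partial D_4$, whose speeds in $X(D_2)$ and $X(D_4)$ are both bounded below. By (C4), $X(D_i)$ is quasi-isometric to $\CC(D_i)$. So the projections of $\gamma[t_1-\kappa n,t_1]$ to $D_2$ and $D_4$ have diameters tending to infinity. The same holds for the projections of $\gamma[t_2,t_2+\kappa n]$ to $D_1$ and $D_3$. Since every curve crossing $\alpha$ cuts some $D_i$, no interval containing $B_{1/N}(t_1)$ is $N$-free when $n$ is large. Thus $N_\alpha(\gamma)\to\infty$, and Theorem \ref{threshold} follows. \qed

\end{document}
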